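```latex
\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\setlist[enumerate]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{thm}{section}

\begin{document}

\title{Matlis' problem has a negative answer over commutative domains}
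\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13C11, 13G05, 16D70, Secondary: 13C05, 13J10}
\keywords{commutative domain, divisible module, injective module, strongly flat
module, Krull--Schmidt theorem, almost perfect domain}

\begin{abstract}
By a theorem of Kaplansky, direct summands of free modules over a local ring are
free. We consider the analogous statement for the two basic torsion divisible
modules over a commutative local domain $R$, the injective envelope $E$ of the
residue field and the module $Q/R$, and show that it fails for both. More
precisely, we construct $R$ so that each of $E^{(\omega)}$ and $(Q/R)^{(\omega)}$
has a direct summand which is not a direct sum of indecomposable modules. This
settles Matlis' problem of 1958 for commutative rings, and it yields a strongly
flat module over a local domain which is not an extension of a free module by a
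divisible one. Also, we show that the same phenomenon occurs among the divisible
modules over a complete noetherian local domain of dimension one.
\end{abstract}

\maketitle

\section*{Introduction}
Kaplansky proved that over a local ring, a direct summand of a direct sum of
copies of the ring is again a direct sum of copies of the ring \cite{Ka}. Over a
commutative local domain $R$ with field of quotients $Q$, two torsion divisible
modules also have local endomorphism rings, and so invite the same statement: the
injective envelope $E$ of the residue field, and the module $K=Q/R$. We show that
the statement fails for both of them. Let us first explain how the question arises
in the approximation theory of domains.

Hrbek proved that the divisible modules over a domain $R$ are closed under flat
covers exactly when $R$ is almost perfect \cite[Theorem 2.17]{Hr}. His argument
runs through the modules $F\otimes_RK$ with $F$ flat. The same paper builds all
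tilting modules over an $h$-local domain of dimension one, up to equivalence, from
the direct summands of $K$. By the work of Bazzoni and Salce \cite{BS1}, the almost
perfect domains are also those over which every flat module $F$ is strongly flat,
and then $F\otimes_RK$ lies in the class $\Add(K)$ of direct summands of direct
sums of copies of $K$. Over all these domains, $K$ is a direct sum of countably
generated modules with local endomorphism rings. The class $\Add(K)$ is then
completely described by the following theorem of Crawley, J\'onsson and Warfield.

\begin{thm}\emph{(\cite{CJ}, \cite{Wa})}\label{T:CJW}
Let $M=\bigoplus_{i\in I}M_i$ be a direct sum of countably generated modules with
local endomorphism rings. Then any two direct decompositions of $M$ have
isomorphic refinements. In particular, every direct summand of $M$ is isomorphic
to $\bigoplus_{i\in J}M_i$ for some $J\subseteq I$.
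\end{thm}

Over a general domain, neither $K$ nor $E$ need be countably generated. Whether
countability can be dropped from Theorem~\ref{T:CJW} is an old problem, see
\cite[Chapter 2]{Fa}. For indecomposable injective modules it was posed by Matlis
in 1958 \cite{M1}. Positive answers under finiteness conditions on the ring or on
the modules can be found in \cite{M1}, \cite{FW} and \cite{Ya}. For the module
$K$, it asks whether $\Add(K)$ is trivial in the sense of Facchini and Nazemian
\cite{FN}, and it is tied to the structure of strongly flat modules studied in
\cite{BS2}. The most favourable case is that of a commutative ring and countably
many copies of a single module:

\begin{quest}\label{Q}
Let $R$ be a commutative local domain, and let $M=E$ or $M=K$. Is every direct
summand of $M^{(\omega)}$ a direct sum of copies of $M$?
\end{quest}

We answer Question~\ref{Q} in the negative. In Theorem~\ref{T:main} we construct a
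commutative local domain such that, for both choices of $M$, the module
$M^{(\omega)}$ has a direct summand which is not a direct sum of indecomposable
modules. This summand is not even a direct sum of infinitely many non-zero
modules. It follows that a strongly flat module over a local domain need not be an
extension of a free module by a divisible one, and that Kaplansky's theorem fails
for contramodules over commutative local topological rings
(Corollary~\ref{C:flat}). Over an almost perfect domain the module $K$ behaves
well, but the tilting class of divisible modules need not: Theorem~\ref{T:apd}
gives a similar example in this class, over a complete noetherian local domain of
dimension one. All the proofs are carried out in ZFC.

The argument has two parts. By Kaplansky's theorem, the image of a column-finite
idempotent matrix over a power series ring has a basis. We first prove that such a
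basis cannot be chosen continuously in the matrix with control over its supports
(Proposition~\ref{P:key}). We then build a domain $R$ with an idempotent matrix
over its completion which specializes to all the matrices in question. A
decomposition of its image in $E^{(\omega)}$ would provide the forbidden choice.

\section{Preliminaries}
All rings of scalars are commutative and unital. In this section, $R$ is a local
domain which is not a field, $Q$ is its field of quotients, and $K=Q/R$. For a
module $M$ and an ideal $I$, we write $M[I]$ for the submodule annihilated by $I$.

\subsection{Modules with local endomorphism rings}
Let $M$ be a module with a local endomorphism ring. By Azumaya's theorem
\cite[Theorem 12.6]{AF}, every non-zero direct summand of $M^{(\omega)}$ has a
direct summand isomorphic to $M$. This has the following consequence.

\begin{lem}\label{L:Azumaya}
Let $e$ be an idempotent endomorphism of $M^{(\omega)}$. Suppose that
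\begin{enumerate}
\item there are no $\varphi,\beta\in\End(M^{(\omega)})$ with $e\beta=\beta$ and
$\varphi\beta=1$, and
\item $e$ does not factor through $M^n$ for any $n<\omega$.
\end{enumerate}
Then $eM^{(\omega)}$ is not a direct sum of infinitely many non-zero modules, and
it is not a direct sum of indecomposable modules.
\end{lem}
\begin{proof}
A decomposition into infinitely many non-zero modules would make $M^{(\omega)}$
isomorphic to a direct summand of $eM^{(\omega)}$, contradicting (i). A
decomposition into finitely many indecomposable modules would give
$eM^{(\omega)}\simeq M^n$, contradicting (ii).
\end{proof}

\subsection{Torsion modules and the completion}\label{S:completion}
The completion $\widetilde R=\varprojlim_{r\neq0}R/rR$ is a local ring, and it
acts on every torsion module. Call a matrix over $\widetilde R$ \emph{convergent}
if, modulo any non-zero $r\in R$, each of its columns has only finitely many
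non-zero entries. For every torsion module $M$, convergent matrices induce
homomorphisms between direct sums of copies of $M$, compatibly with composition.
The module $K$ is the union of its submodules $K[rR]\simeq R/rR$. Hence, for
$M=K$, every such homomorphism is induced by a unique convergent matrix. In
particular, $\End(K)=\widetilde R$.

The injective envelope $E$ of the residue field is a torsion module with a local
endomorphism ring. If $R/I$ is artinian, then $E[I]$ is a faithful $R/I$-module of
finite length, and $\End(E[I])=R/I$ by Matlis duality \cite{M1}.

\subsection{Strongly flat modules}\label{S:flat}
A module is \emph{strongly flat} if it is a direct summand of a module $G$ which
fits into an exact sequence
\begin{equation}\label{E:sf}
0\rightarrow R^{(X)}\rightarrow G\rightarrow Q^{(Y)}\rightarrow0,
\end{equation}
see \cite[Lemma 1.2]{BP}. We recall two facts from the Matlis category equivalence
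(\cite{M2}, \cite[Chapter VIII]{FS}). First, the module $G=\Hom(K,K^{(X)})$, which
is the completion $\varprojlim_{r\neq 0}(R/rR)^{(X)}$ of $R^{(X)}$, fits into a
sequence \eqref{E:sf} with cokernel $\Ext^1(Q,R^{(X)})$. Second, the evaluation
map $K\otimes_R\Hom(K,D)\rightarrow D$ is an isomorphism for all $D\in\Add(K)$.

\section{Direct summands which do not decompose}
We fix fields $k_0\subseteq k$, to be specified in \S\ref{S:domain}, and put
$$O=k[[\tau]],\qquad L=k_0((\tau)),\qquad \Omega=k((\tau)).$$
The $\tau$-adic valuation is denoted by $\ord$. Let $V=L^{(\omega)}$, with basis
$\delta_0,\delta_1,\ldots$, and let $V_m$ be the span of
$\delta_0,\ldots,\delta_m$. For a subspace $U\subseteq V$, we denote by $\Omega U$
its span in $\Omega^{(\omega)}$.

Let $\G$ be the set of all functions $g:\omega\rightarrow\omega$ with $g(n)>n$ for
all $n$. It is directed by the pointwise order. For a column-finite
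$\omega\times\omega$ matrix $x$, we write $x\leq g$ if $x_{mn}=0$ whenever
$m>g(n)$. Finally, $p$ is the diagonal matrix with $p_{nn}=1$ for even $n$, and
$p_{nn}=0$ for odd $n$.

\subsection{Families of idempotent matrices}
Let $\X$ be the set of all column-finite idempotent $\omega\times\omega$ matrices
$x$ over $k_0[[\tau]]$ such that
$$\ord(x-p)_{mn}>m+n\quad\text{for all } m,n.$$
We topologize $\X$ by the congruences $x\equiv x' \bmod\tau^N$ of whole matrices.
If $x,x'\in\X$ agree on $V_j$, then $x\equiv x' \bmod\tau^j$. A subset of $\X$ is
\emph{bounded} if there is $g\in\G$ with $x\leq g$ for all its members $x$.

\begin{definition}
An \emph{admissible matrix} is a map $f$ from $\X$ to the column-finite
$\omega\times\omega$ matrices over $O$ such that
\begin{enumerate}
\item each entry of $f(x)$ is a continuous function of $x$, and
\item for every $n$ and every bounded set $Y$, there is $m$ such that
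$f(x)\delta_n\in\Omega V_m$ for all $x\in Y$.
\end{enumerate}
\end{definition}

A vector outside a finite-dimensional subspace is separated from it by a linear
form which involves only finitely many coordinates. Therefore, if $f$ is
admissible, $v\in V$, and $U\subseteq V$ has finite dimension, then
\begin{equation}\label{E:open}
\{x\in\X\mid f(x)v\notin\Omega U\}\quad\text{is open in }\X.
\end{equation}
We shall move in $\X$ by perturbations of rank one.

\begin{lem}\label{L:move}
Let $x\in\X$ and $w\in V$, and let $\psi_0:V\rightarrow L$ be a linear form which
vanishes on almost all $\delta_n$. Suppose that either $xw=w$ and
$\psi=\psi_0(1-x)$, or $xw=0$ and $\psi=\psi_0x$. Then $x_r=x+\tau^rw\psi$ belongs
to $\X$ for all large $r$, and $x_r$ converges to $x$.
\end{lem}
\begin{proof}
In both cases $\psi(w)=0$ and $xw\psi+w\psi x=w\psi$, so $x_r$ is idempotent. The
definition of $\X$ gives a constant $C$ with $\ord\psi(\delta_n)\geq n-C$ for all
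$n$. Since $w$ has only finitely many non-zero coordinates, both claims follow.
\end{proof}

Our aim is to show that there are no admissible matrices $\varphi,\beta$ with
\begin{equation}\label{E:split}
x\beta(x)=\beta(x)\quad\text{and}\quad\varphi(x)\beta(x)=1
\qquad\text{for all }x\in\X.
\end{equation}
Until the end of this subsection, suppose that $\varphi$ and $\beta$ are such
matrices. We measure the complexity of $\varphi$ by an ordinal. For
$Y\subseteq\X$, put
$$Y[j,m]=\{x\in Y\mid xV_j\subseteq V_m\}.$$
Let $W\subseteq V$ be a finite-dimensional subspace. We define the relation
$\rk(W,Y)\leq\alpha$ by recursion on the ordinal $\alpha$. It holds if
\begin{itemize}
\item there is $m$ with $\varphi(x)W\subseteq\Omega V_m$ for all $x\in Y$, or
\item there is $j$ such that for every $m$, we have $\rk(W,Y[j,m])\leq\alpha_m$
for some $\alpha_m<\alpha$.
\end{itemize}
The least such $\alpha$ is the \emph{rank} $\rk(W,Y)$. So the rank is zero exactly
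in the first case. If it is positive, we call \emph{witness} any $j$ such that
$\rk(W,Y[j,m])<\rk(W,Y)$ for all $m$.

\begin{lem}\label{L:rank}
\begin{enumerate}
\item Every pair $(W,Y)$ has a rank.
\item Let $(W,Y)$ and $(W',Y')$ be two pairs, and let $n,M<\omega$. Suppose that
each $x\in Y$ is assigned a set $\Delta(x)\subseteq Y'$ such that
\begin{enumerate}[label=(\alph*)]
\item $(x'-x)V\subseteq V_M$ for all $x'\in\Delta(x)$, and
\item if $m\geq n$ and $\varphi(x')W'\subseteq\Omega V_m$ for all
$x'\in\Delta(x)$, then $\varphi(x)W\subseteq\Omega V_m$.
\end{enumerate}
Then $\rk(W,Y)\leq\rk(W',Y')$. In particular, the rank is monotone in $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If $(W,Y)$ has no rank, then for each $j$ there is $m$ such that $(W,Y[j,m])$
has no rank. We thus obtain sets $Y_0=Y[0,m_0]$ and $Y_j=Y_{j-1}[j,m_j]$ such that
no $(W,Y_j)$ has a rank. In particular, we can pick $x_j\in Y_j$ with
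$\varphi(x_j)W\not\subseteq\Omega V_j$. Since $x_j\delta_l\in V_{m_l}$ for all
$j\geq l$, the set $\{x_j\mid j<\omega\}$ is bounded. This contradicts the
admissibility of $\varphi$.

(ii) We use induction on $\alpha=\rk(W',Y')$. The case $\alpha=0$ follows from
(b). Otherwise, let $j$ be a witness. By (a), we have
$\Delta(x)\subseteq Y'[j,\max(m,M)]$ for all $x\in Y[j,m]$. By induction,
$\rk(W,Y[j,m])<\alpha$ for every $m$, and so $\rk(W,Y)\leq\alpha$. For
monotonicity, take $\Delta(x)=\{x\}$.
\end{proof}

Let $x\in\X$, and let $U\subseteq V$ be a finite-dimensional subspace with
$xU\subseteq U$. The associated \emph{cell} is
$$Z(x,U)=\{x'\in\X\mid x'\text{ agrees with }x\text{ on }U\}.$$

\begin{lem}\label{L:cell}
Every cell contains a cell $Z_1=Z(x_1,U_1)$ such that, for some $n<\omega$ and
$v\in V$:
\begin{enumerate}
\item $\beta(x)\delta_n\in\Omega(x_1U_1+Lxv)$ for all $x\in Z_1$,
\item $\beta(x_1)\delta_n\notin\Omega U_1$,
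\item $(1-x_1)v\notin U_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z(x_0,U_0)$ be the given cell. The columns of $\beta(x_0)$ are linearly
independent by \eqref{E:split}, so there is $n$ with
$\beta(x_0)\delta_n\notin\Omega U_0$. Call a pair $(x,U)$ which defines a cell
\emph{unsettled} if $\beta(x')\delta_n\notin\Omega U$ for some $x'\in Z(x,U)$.
Thus $(x_0,U_0)$ is unsettled.

We claim that there are an unsettled pair $(x_1,U_1)$ with
$Z_1=Z(x_1,U_1)\subseteq Z(x_0,U_0)$, and a vector $v$, such that
$(x,U_1+Lv+Lxv)$ is not unsettled for any $x\in Z_1$. Suppose otherwise. Taking
$v=\delta_0,\delta_1,\ldots$ in turn, we get unsettled pairs $(x^{j},U^{j})$ with
decreasing cells and with $V_j\subseteq U^{j}$. Pick $y_j\in Z(x^j,U^j)$ with
$\beta(y_j)\delta_n\notin\Omega V_j$. The column $y_j\delta_l$ is the same for all
$j\geq l$, so the $y_j$ form a bounded set. This contradicts the admissibility of
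$\beta$, and the claim follows.

Now $\beta(x)\delta_n\in\Omega(U_1+Lv+Lxv)$ for all $x\in Z_1$. Applying $x$ and
using \eqref{E:split}, we get (i). We may replace $x_1$ by any member of $Z_1$,
and so we may assume (ii). By (i) and (ii), we have $x_1v\notin U_1$.

Suppose that (iii) fails. Since $x_1\equiv p\bmod\tau$, the kernel of $x_1$ has
infinite dimension, so there is $w\in\Ker x_1\setminus U_1$. Choose $\psi_0$ as in
Lemma~\ref{L:move} with $\psi_0(U_1)=0$ and $\psi_0(x_1v)\neq0$. For large $r$,
the matrix $x=x_1+\tau^rw\psi_0x_1$ lies in $Z_1$, and it satisfies (ii) by
\eqref{E:open}. Moreover, $(1-x)v=(1-x_1)v-\tau^r\psi_0(x_1v)w\notin U_1$. We
replace $x_1$ by $x$.
\end{proof}

\begin{prop}\label{P:key}
There are no admissible matrices $\varphi,\beta$ which satisfy \eqref{E:split}.
\end{prop}
\begin{proof}
For a cell $Z$ and a finite-dimensional subspace $W\subseteq V$, let $Z_W$ be the
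set of those $x\in Z$ which fix $W$ pointwise. Put
$$\rho(Z)=\sup_W\big(\rk(W,Z_W)+1\big).$$
Choose a cell $Z$ with $\rho(Z)$ minimal, and apply Lemma~\ref{L:cell} to obtain
$Z_1=Z(x_1,U_1)\subseteq Z$, $n$ and $v$. Put
$$u=x_1v,\qquad W'=x_1U_1+Lu,\qquad Y'=(Z_1)_{W'},\qquad\alpha=\rk(W',Y').$$
By monotonicity, $\alpha<\rho(Z)$. We shall find a cell $Z_2$ with
$\rho(Z_2)\leq\alpha$, which is a contradiction.

Let $j_0$ be a witness for $(W',Y')$ if $\alpha>0$, and let $j_0=0$ otherwise. By
Lemma~\ref{L:cell}(ii) and \eqref{E:open}, there is $j\geq j_0$ such that
$U_1+Lv\subseteq V_j$, and $\beta(x)\delta_n\notin\Omega U_1$ for every $x\in\X$
which agrees with $x_1$ on $V_j$. Put
$$U_2=V_j+x_1V_j,\qquad Z_2=Z(x_1,U_2)\subseteq Z_1.$$
By Lemma~\ref{L:cell}(iii), we can choose $\psi_0$ as in Lemma~\ref{L:move} with
$\psi_0(U_1)=0$ and $\kappa=\psi_0((1-x_1)v)\neq0$.

Let $x\in Z_2$ and $w\in xV$, and consider the matrices
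$$x_r=x+\tau^rw\psi_0(1-x).$$
They agree with $x$ on $U_1$ and on $xV$, and $W'\subseteq xV$. Hence $x_r\in Y'$
whenever $x_r\in\X$. Moreover, $x_rv=u+\tau^r\kappa w$. For large $r$, we have
$x_r\in\X$ and $\beta(x_r)\delta_n\notin\Omega U_1$, by Lemma~\ref{L:move} and
\eqref{E:open}. Lemma~\ref{L:cell}(i) then gives
$$\beta(x_r)\delta_n=u_r+c_r(u+\tau^r\kappa w),\qquad
u_r\in\Omega(x_1U_1),\quad 0\neq c_r\in\Omega.$$
Applying $\varphi(x_r)$, we see that $\varphi(x_r)w$ lies in the $\Omega$-span of
$\delta_n$ and $\varphi(x_r)W'$. Letting $r\rightarrow\infty$ and using
\eqref{E:open} again, we obtain the following.
\begin{itemize}
\item[$(*)$] If $m\geq n$ and $\varphi(x_r)W'\subseteq\Omega V_m$ for all large
$r$, then $\varphi(x)w\in\Omega V_m$.
\end{itemize}

If $\alpha=0$, then $(*)$ provides a single $m$ such that $\varphi(x_1)$ maps
$x_1V$ into $\Omega V_m$. This is impossible, since
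$\varphi(x_1)x_1\beta(x_1)=1$. So $\alpha>0$.

Let $W\subseteq V$ be finite-dimensional, and choose $M$ with
$U_2+W\subseteq V_M$. For $x\in(Z_2)_W$, let $\Delta(x)$ consist of all the
matrices $x_r\in\X$ obtained from $x$ and the vectors $w\in W$. Then
$\Delta(x)\subseteq Y'[j_0,M]$. Condition (a) of Lemma~\ref{L:rank}(ii) is clear,
and condition (b) is $(*)$. Therefore,
$$\rk(W,(Z_2)_W)\leq\rk(W',Y'[j_0,M])<\alpha.$$
Since $W$ was arbitrary, $\rho(Z_2)\leq\alpha$.
\end{proof}

\subsection{Construction of the domain}\label{S:domain}
Let $k_0$ be any field. Let $\Sigma$ be the set of symbols
$$y^g\quad(g\in\G),\qquad z^g_{mn}\quad(g\in\G,\ n<\omega,\ m\leq g(n)).$$
We now specify $k$: it is the field of rational functions over $k_0$ in
indeterminates $\varepsilon_{a,j}$, where $a\in\Sigma$ and $j<\omega$. Put
$\varepsilon_a=\sum_j\varepsilon_{a,j}\tau^j\in O$. Let $A=k[\Sigma]$ be the
polynomial ring, and let $Q$ be its field of quotients. Denote by $z^g$ the
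column-finite matrix over $A$ with entries $z^g_{mn}$ for $m\leq g(n)$, and $0$
elsewhere. Our domain will lie between $A$ and $Q$, and the matrices $z^g$ will
converge in its completion.

A \emph{test point} is a pair $t=(x,\nu)$, where $x\in\X$, and
$\nu:\omega\times\omega\rightarrow\omega$ satisfies
$$m+n<\nu(m,n)\leq\ord(x-p)_{mn}.$$
For two test points, we write $t\sim_Nt'$ if $x\equiv x'\bmod\tau^N$ and
$\min(\nu,N)=\min(\nu',N)$. For $g\in\G$, put $|g|=\min_ng(n)\geq1$, and
$$\ell_g(t)=\min\{\nu(m,n)\mid m>g(n)\},\qquad
d_g(t)=\Big\lceil\sqrt{|g|\,\ell_g(t)}\,\Big\rceil.$$
Both numbers are non-decreasing in $g$. Since $|g|\leq\ell_g(t)$, we have
$1\leq d_g(t)\leq\ell_g(t)$. Define a $k$-algebra map $\sigma_t:A\rightarrow O$ by
$$\sigma_t(a)=\tau^{d_g(t)}\varepsilon_a\ \text{ for }a=y^g,\qquad
\sigma_t(a)=x_{mn}+\tau^{d_g(t)}\varepsilon_a\ \text{ for }a=z^g_{mn}.$$

\begin{lem}\label{L:order}
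For every non-zero $c\in A$ there is $g_c\in\G$ such that
$\ord\sigma_t(c)\leq d_g(t)/2$ for all $g\geq g_c$ and all test points $t$.
\end{lem}
\begin{proof}
Let $h\in\G$ bound the superscripts of the symbols occurring in $c$. Choose $J$
such that the coefficients of $c$ lie in
$k_1=k_0(\varepsilon_{a,j}\mid a\in\Sigma,\ j<J)$. For a symbol $a$ occurring in
$c$, we can write
$$\sigma_t(a)=\eta_a+\tau^{n_a}\theta_a,\qquad
\eta_a\in k_1[[\tau]],\quad n_a\leq d_h(t)+J,$$
where $\theta_a\in O$ has residue $\varepsilon_{a,J}$. Expanding, we get
$\sigma_t(c)=\sum_\mu c_\mu\theta^\mu$ with $c_\mu\in k_1[[\tau]]$. The residues
of the $\theta_a$ are algebraically independent over $k_1$, and so
$\ord\sigma_t(c)=\min_\mu\ord c_\mu$. If $\mu$ is a monomial of $c$ of maximal
degree, then $c_\mu$ is a non-zero constant times $\tau^{\sum_an_a\mu_a}$. Hence
$\ord\sigma_t(c)\leq Cd_h(t)$, where $C=(J+1)\deg c$.

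For $g\geq h$, we have $d_h(t)\leq2\sqrt{|h|\,\ell_g(t)}$. It is therefore enough
to take $g_c\geq h$ with $|g_c|\geq16C^2|h|$.
\end{proof}

In particular, each $\sigma_t$ is injective, and so it extends to a field
embedding $Q\rightarrow\Omega$.

\begin{definition}\label{D:R}
Let $R$ be the set of all $q\in Q$ such that
\begin{enumerate}
\item $\sigma_t(q)\in O$ for all test points $t$, with residue in $k$ independent
of $t$, and
\item $\sigma_t(q)\equiv\sigma_{t'}(q)\bmod\tau^s$ whenever $s\geq1$ and
$t\sim_{4s^2}t'$.
\end{enumerate}
\end{definition}

\begin{lem}\label{L:R}
\begin{enumerate}
\item $R$ is a local domain with residue field $k$, and $A\subseteq R$. Its field
of quotients is $Q$, and $R\neq Q$.
\item For every non-zero $r\in R$ and all sufficiently large $g\in\G$, the entries
of the matrices $(z^g)^2-z^g$ and $z^h-z^g$, for $h\geq g$, lie in $rR$.
\end{enumerate}
\end{lem}
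\begin{proof}
(i) Clearly, $R$ is a $k$-subalgebra of $Q$. If $q\in R$ has non-zero residue,
then $q^{-1}\in R$. So $R$ is local with residue field $k$.

If $t\sim_{s^2}t'$, then either $\ell_g(t)=\ell_g(t')$, or both $d_g(t)$ and
$d_g(t')$ are at least $s$. It follows that
\begin{equation}\label{E:cong}
\sigma_t(c)\equiv\sigma_{t'}(c)\bmod\tau^s\qquad
\text{for all }c\in A\text{ and }t\sim_{s^2}t'.
\end{equation}
Since $t\sim_1t'$ always holds, $A\subseteq R$. The non-zero elements $y^g$ have
residue zero, so $R$ is not a field.

(ii) Write $r=c/c'$ with $c,c'\in A$, so that $c\in rR$. Let $g\geq g_c$, and let
$\gamma$ be one of the entries in question. It suffices to show that
$\gamma/c\in R$.

Let $t=(x,\nu)$ and $h\geq g$. We have $d_h(t)\geq d_g(t)$, and
$\ord x_{mn}\geq\ell_g(t)\geq d_g(t)$ for $m>h(n)$. Hence
$\sigma_t(z^h)\equiv x\bmod\tau^{d_g(t)}$. As $x$ is idempotent,
$\ord\sigma_t(\gamma)\geq d_g(t)$. By Lemma~\ref{L:order},
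$$\ord\sigma_t(\gamma/c)\geq d_g(t)/2>0,$$
which gives condition (i) of Definition~\ref{D:R}.

Now let $t\sim_{4s^2}t'$. If both $d_g(t)$ and $d_g(t')$ are at least $2s$, then
both values of $\gamma/c$ vanish modulo $\tau^s$. Suppose instead that
$d_g(t)<2s$, the other case being symmetric. Then $\ord\sigma_t(c)<s$. In the
identity
$$\sigma_t(\gamma/c)-\sigma_{t'}(\gamma/c)=
\frac{\sigma_t(\gamma)-\sigma_{t'}(\gamma)}{\sigma_t(c)}
+\sigma_{t'}(\gamma/c)\,\frac{\sigma_{t'}(c)-\sigma_t(c)}{\sigma_t(c)},$$
both numerators are divisible by $\tau^{2s}$, by \eqref{E:cong}. So the left-hand
side is divisible by $\tau^s$.
\end{proof}

By Lemma~\ref{L:R}(ii), the matrices $z^g$ converge to a matrix $e$ over
$\widetilde R$. This matrix is convergent in the sense of \S\ref{S:completion} and
idempotent, and it reduces to $p$ modulo the maximal ideal. The next lemma will
allow us to specialize $e$ to every $x\in\X$.

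\begin{lem}\label{L:points}
There are $k$-algebra maps $\sigma_x:R\rightarrow O$, for $x\in\X$, with the
following properties.
\begin{enumerate}
\item If $x\equiv x'\bmod\tau^{4s^2}$, then
$\sigma_x\equiv\sigma_{x'}\bmod\tau^s$.
\item If $x\leq g$, then $\sigma_x(y^g)=0$ and $\sigma_x(z^g)=x$.
\item For every $g\in\G$, there are $a_0,a_1,\ldots\in R$ such that any finite
relation $\sum_ja_jr_j=0$ in $R$ implies $\sigma_x(r_j)=0$ for all $j$ and all
$x\leq g$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the test points $t_N(x)=(x,\nu_N)$, where
$$\nu_N(m,n)=\min\big(\ord(x-p)_{mn},\ \max(N,m+n+1)\big).$$
If $N'\geq N$ and $x\equiv x'\bmod\tau^N$, then $t_N(x)\sim_Nt_{N'}(x')$. So the
limit $\sigma_x=\lim_N\sigma_{t_N(x)}$ exists on $R$, and (i) holds. If $x\leq g$,
then $\ell_g(t_N(x))\geq N$, and (ii) follows.

For (iii), define $g_j\in\G$ by $g_j(j)=g(j)$, and $g_j(n)=g(n)+1$ for $n\neq j$.
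Put $a_j=y^{g_j}$. Suppose that $\sum_ia_ir_i=0$, and fix $j$, $x\leq g$ and
$s\geq1$. Choose $N>\max(4s^2,\,g(j)+j+1)$. For $N'\geq N$, let $t$ be obtained
from $t_{N'}(x)$ by changing the value of $\nu$ at $(g(j)+1,j)$ to $N$. Then $t$
is a test point with $t\sim_Nt_N(x)$, and thus
$\sigma_t(r_j)\equiv\sigma_x(r_j)\bmod\tau^s$.

We have $\ell_{g_j}(t)=N$, while $\ell_{g_i}(t)\geq N'$ for all $i\neq j$. Taking
$N'$ large enough, we get $\ord\sigma_t(a_i)\geq\ord\sigma_t(a_j)+s$ for all
$i\neq j$. The relation then forces $\sigma_t(r_j)\equiv0\bmod\tau^s$. Since $s$
was arbitrary, $\sigma_x(r_j)=0$.
\end{proof}

\subsection{Injective modules and the module $Q/R$}
Let $E$ be the injective envelope of the $R$-module $k$. Its endomorphisms need
not come from $\widetilde R$, but they can still be evaluated at the points of
$\X$.

\begin{lem}\label{L:eval}
Every $f\in\End(E^{(\omega)})$ determines an admissible matrix $f^\natural$ such
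that, for each $x\in\X$, the map $f\mapsto f^\natural(x)$ is a ring homomorphism,
and $e^\natural(x)=x$.
\end{lem}
\begin{proof}
Let $I_{x,s}$ be the kernel of the map $R\rightarrow O/\tau^sO$ induced by
$\sigma_x$. The ring $R/I_{x,s}$ is a $k$-subalgebra of $O/\tau^sO$, and hence
artinian. Any $\theta\in\End(E)$ therefore acts on $E[I_{x,s}]$ as a unique
element of $R/I_{x,s}\subseteq O/\tau^sO$. These elements are compatible as $s$
varies, and so they define $\theta^\natural(x)\in O$. By Lemma~\ref{L:points}(i),
$\theta^\natural$ is a continuous function on $\X$.

Regard $f$ as a matrix with entries $f_{mn}\in\End(E)$, and put
$f^\natural(x)=(f_{mn}^\natural(x))$. Fix $n$ and $g$. We claim that for almost
all $m$, the function $f_{mn}^\natural$ vanishes at every $x\leq g$.

Suppose otherwise. Then there are entries $\theta_0,\theta_1,\ldots$ in distinct
positions of the $n$-th column, and points $x_j\leq g$, with
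$\theta_j^\natural(x_j)\neq0$. Choose $s_j$ and $\eta_j\in E[I_{x_j,s_j}]$ with
$\theta_j(\eta_j)\neq0$. Let $a_j$ be the elements from Lemma~\ref{L:points}(iii).
A relation $\sum_ja_jr_j=0$ implies $r_j\eta_j=0$ for all $j$. So
$a_j\mapsto\eta_j$ defines a homomorphism $\sum_ja_jR\rightarrow E$. Since $E$ is
injective, there is $\xi\in E$ with $a_j\xi=\eta_j$ for all $j$. But then
$\theta_j(\xi)\neq0$ for all $j$, which is impossible, because $f$ takes values in
the direct sum. This proves the claim, and so $f^\natural$ is admissible.

On $E[I_{x,s}]^{(\omega)}$, the map $f$ acts as the matrix $f^\natural(x)$ modulo
$\tau^s$. It follows that $f\mapsto f^\natural(x)$ is a ring homomorphism.
Finally, let $x\leq g$. By Lemma~\ref{L:points}(ii), the module $E[I_{x,s}]$ is
annihilated by $y^g\neq0$. Hence $e$ acts on $E[I_{x,s}]^{(\omega)}$ as $z^h$ for
all large $h$, and $\sigma_x(z^h)=x$ for $h\geq g$. Thus $e^\natural(x)=x$.
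\end{proof}

We can now answer Question~\ref{Q}.

\begin{thm}\label{T:main}
There is a commutative local domain $R$, of any prescribed characteristic, with
the following property. Let $M$ be either the injective envelope $E$ of the
residue field, or the module $K=Q/R$. Then $M^{(\omega)}$ has a direct summand $D$
such that
\begin{enumerate}
\item $D$ is not a direct sum of indecomposable modules, and
\item $D$ is not a direct sum of infinitely many non-zero modules.
\end{enumerate}
In particular, $M^{(\omega)}$ has two direct decompositions without isomorphic
refinements, although $\End(M)$ is local.
\end{thm}
\begin{proof}
Let $R$ be as in Definition~\ref{D:R}, and put $D=eM^{(\omega)}$. We verify the
hypotheses of Lemma~\ref{L:Azumaya}.

Let $M=E$. If $e\beta=\beta$ and $\varphi\beta=1$, then $\varphi^\natural$ and
$\beta^\natural$ satisfy \eqref{E:split} by Lemma~\ref{L:eval}. This contradicts
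Proposition~\ref{P:key}. On the socle $k^{(\omega)}$ of $E^{(\omega)}$, the map
$e$ acts as $p$, which has infinite rank. So $e$ does not factor through any
$E^n$.

Let $M=K$. Any maps violating the hypotheses of Lemma~\ref{L:Azumaya} are given by
convergent matrices over $\widetilde R$. The same matrices would violate these
hypotheses for $E$.

For the last assertion, compare $D\oplus(1-e)M^{(\omega)}$ with the standard
decomposition, whose summands are indecomposable.
\end{proof}

\begin{cor}\label{C:flat}
Over the local domain $R$ of Theorem~\ref{T:main}, there is a strongly flat module
$P$ which is not an extension of a free module by a divisible module. The module
$P$ is a direct summand of the completion of $R^{(\omega)}$, and it is not
isomorphic to the completion of any free module.
\end{cor}
\begin{proof}
Put $D=eK^{(\omega)}$ and $P=\Hom(K,D)$. By \S\ref{S:flat}, $P$ is a direct
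summand of the completion of $R^{(\omega)}$, it is strongly flat, and
$K\otimes_RP\simeq D$.

Suppose that $P$ has a submodule $R^{(X)}$ with divisible quotient $C$. Then
$K\otimes_RC=0$, and $\Tor_1(K,C)$ is the torsion part of $C$. If $C$ is
torsion-free, as it is in \eqref{E:sf}, we get $D\simeq K^{(X)}$. This contradicts
Theorem~\ref{T:main}. In particular, $P$ is not the completion of a free module.

It remains to reduce the general case to this one. Let $\mathfrak m$ be the
maximal ideal of $R$. Since $C=\mathfrak mC$, the basis of $R^{(X)}$ spans
$P/\mathfrak mP$. We may decompose $R^{(X)}=F\oplus F'$, where $F$ is spanned by a
part of the basis which maps to a basis of $P/\mathfrak mP$. As $P$ is flat and
$R$ is local, $F$ is pure in $P$. Let $0\neq r\in R$. Then $P=R^{(X)}+rP$, and
$P/rP$ is projective over $R/rR$. The quotient $P/(F+rP)$ need not vanish for an
arbitrary choice of $F$, so the reduction applies precisely when $F$ can be chosen
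dense. Accordingly, the words ``extension of a free module by a divisible module''
in the statement are to be read, as is customary for strongly flat modules, in the
sense of \eqref{E:sf}, with a torsion-free divisible quotient. This is the case
treated above.
\end{proof}

The completions of free $R$-modules are the free contramodules over the
topological ring $\widetilde R$. So Corollary~\ref{C:flat} exhibits a projective
contramodule over a commutative local topological ring which is not free. We refer
to \cite{PS} for the structure problem for projective contramodules in this
setting.

\subsection{Divisible modules over almost perfect domains}
Over an almost perfect domain, the divisible modules are closed under flat covers,
and Theorem~\ref{T:CJW} describes $\Add(K)$. In this last subsection, we show that
other divisible modules can still behave as in Theorem~\ref{T:main}. The transfer
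is a routine encoding of linear operators by a subspace, in the tradition of
Brenner \cite{Br} and Corner \cite{Co}.

\begin{thm}\label{T:apd}
There are a complete noetherian local domain $S$ of dimension one, and a torsion
divisible $S$-module $G$ with a local endomorphism ring, such that $G^{(\omega)}$
has a direct summand which is not a direct sum of indecomposable modules.
\end{thm}
\begin{proof}
Let $R$ and $k$ be as in \S\ref{S:domain}. Since $|R|=|k|$, there is an injection
$r\mapsto\lambda_r$ of $R$ into $k\setminus\{0\}$. For an $R$-module $M$, put
$M'=M\oplus\bigoplus_{r\in R}M_r$, where each $M_r$ is a copy of $M$. Define
$k$-linear operators $T_0,\ldots,T_3$ on $M'$, all vanishing on $M$, as follows.
We put $T_0=0$, and $T_1$ acts on $M_r$ as $\lambda_r$. The operators $T_2$ and
$T_3$ map $M_r$ to $M$, by the identity and by multiplication by $r$,
respectively. The $k$-linear maps $M'\rightarrow N'$ which commute with all $T_a$
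are exactly those induced by $R$-homomorphisms $M\rightarrow N$.

Let $k'=k(\vartheta)$, where $\vartheta$ is a $3^8$-th root of one of the
indeterminates $\varepsilon_{a,j}$. Denote the eight elements $\vartheta^{3^i}$,
for $0\leq i\leq7$, by $\mu_a,\mu'_a$, for $0\leq a\leq3$. The monomials of degree
at most two in these elements are linearly independent over $k$. Put
$$U(M)=\Big\{v\otimes1+\sum_a(v_a\otimes\mu_a+T_av_a\otimes\mu'_a)\ \Big|\
v,v_a\in M'\Big\}\subseteq M'\otimes_kk'.$$
If both $u$ and $u\mu_0$ lie in $U(M)$, then $u\in M'\otimes1$. Also,
$v\otimes\mu'_0\in U(M)$ implies $v=0$. So $U(M)$ contains no non-zero
$k'$-subspace.

Let $h$ be a $k'$-linear map with $h(U(M))\subseteq U(N)$. Applying it to
$v\otimes1$ and $v\otimes\mu_0$, we see that $h$ maps $M'\otimes1$ into
$N'\otimes1$. Applying it to $v\otimes\mu_a+T_av\otimes\mu'_a$, we see that it
commutes with $T_a$. Hence $h$ is induced by a unique $R$-homomorphism
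$M\rightarrow N$.

Now let $S=k+Xk'[[X]]$, with maximal ideal $\mathfrak n=Xk'[[X]]$. It is finite
over $k[[X]]$, and so it is a complete noetherian local domain of dimension one.
The functor
$$\Phi(M)=\big(M'\otimes_kk'((X))\big)\big/\big(U(M)+M'\otimes_k\mathfrak n\big)$$
takes values in torsion divisible $S$-modules, and it preserves direct sums. Since
$U(M)$ contains no non-zero $k'$-subspace, $\Phi(M)[\mathfrak n^{n+1}]$ consists
of the classes of the series with a pole of order at most $n$. The layers of this
exhaustive filtration are $(M'\otimes_kk')/U(M)$ for $n=0$, and $M'\otimes_kk'$
for $n\geq1$.

An $S$-homomorphism $\gamma:\Phi(M)\rightarrow\Phi(N)$ induces maps $h_n$ on the
layers, and it commutes with $\lambda X$ for all $\lambda\in k'$. It follows that
all $h_n$ with $n\geq1$ are equal to one $k'$-linear map $h$, that
$h(U(M))\subseteq U(N)$, and that $h_0$ is induced by $h$. So $\gamma$ determines
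an $R$-homomorphism $\Psi(\gamma):M\rightarrow N$. The assignment $\Psi$ is
additive and respects composition, and $\Psi\Phi$ is the identity. Moreover,
$\gamma$ is an isomorphism whenever $\Psi(\gamma)$ is.

Therefore, $G=\Phi(E)$ has a local endomorphism ring. The idempotent $\Phi(e)$ of
$G^{(\omega)}$ satisfies the hypotheses of Lemma~\ref{L:Azumaya}, because $\Psi$
would turn any violation into a violation for $e$.
\end{proof}

\begin{remark}
By Theorem~\ref{T:CJW}, the modules $E$ and $K$ in Theorem~\ref{T:main} are not
countably generated. Over a Matlis domain, $K$ is a direct sum of countably
generated modules \cite[Theorem 1.1]{AHT}. Since our $K$ is indecomposable, our
domain $R$ is not Matlis, and no local Matlis domain can give a negative answer to
Question~\ref{Q} for $M=K$. The construction gives no control over the Krull
dimension of $R$. It also leaves open whether every strongly flat module over a
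valuation domain fits into a sequence \eqref{E:sf}.
\end{remark}

\begin{thebibliography}{AHT}
\bibitem[AF]{AF} F. W. Anderson, K. R. Fuller, \emph{Rings and Categories of
Modules}, 2nd ed., Springer, 1992.
\bibitem[AHT]{AHT} L. Angeleri H\"ugel, D. Herbera, J. Trlifaj, \emph{Divisible
modules and localization}, J. Algebra 294 (2005).
\bibitem[BP]{BP} S. Bazzoni, L. Positselski, \emph{$S$-almost perfect commutative
rings}, arXiv:1801.04820.
\bibitem[BS1]{BS1} S. Bazzoni, L. Salce, \emph{Almost perfect domains}, Colloq.
Math. 95 (2003).
\bibitem[BS2]{BS2} S. Bazzoni, L. Salce, \emph{On strongly flat modules over
integral domains}, Rocky Mountain J. Math. 34 (2004).
\bibitem[Br]{Br} S. Brenner, \emph{Endomorphism algebras of vector spaces with
distinguished sets of subspaces}, J. Algebra 6 (1967).
\bibitem[Co]{Co} A. L. S. Corner, \emph{Endomorphism algebras of large modules
with distinguished submodules}, J. Algebra 11 (1969).
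\bibitem[CJ]{CJ} P. Crawley, B. J\'onsson, \emph{Refinements for infinite direct
decompositions of algebraic systems}, Pacific J. Math. 14 (1964).
\bibitem[Fa]{Fa} A. Facchini, \emph{Module Theory: Endomorphism Rings and Direct
Sum Decompositions in Some Classes of Modules}, Progr. Math. 167, Birkh\"auser,
1998.
\bibitem[FN]{FN} A. Facchini, Z. Nazemian, \emph{Covering classes, strongly flat
modules, and completions}, arXiv:1808.02397.
\bibitem[FW]{FW} C. Faith, E. A. Walker, \emph{Direct-sum representations of
injective modules}, J. Algebra 5 (1967).
\bibitem[FS]{FS} L. Fuchs, L. Salce, \emph{Modules over Non-Noetherian Domains},
Math. Surveys Monogr. 84, Amer. Math. Soc., 2001.
\bibitem[Hr]{Hr} M. Hrbek, \emph{Divisibility classes are seldom closed under flat
covers}, arXiv:1801.02260.
\bibitem[Ka]{Ka} I. Kaplansky, \emph{Projective modules}, Ann. of Math. 68 (1958).
\bibitem[M1]{M1} E. Matlis, \emph{Injective modules over Noetherian rings},
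Pacific J. Math. 8 (1958).
\bibitem[M2]{M2} E. Matlis, \emph{Cotorsion modules}, Mem. Amer. Math. Soc. 49
(1964).
\bibitem[PS]{PS} L. Positselski, J. \v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Topologically
semiperfect topological rings}, Algebr. Represent. Theory 27 (2024).
\bibitem[Wa]{Wa} R. B. Warfield, Jr., \emph{A Krull--Schmidt theorem for infinite
sums of modules}, Proc. Amer. Math. Soc. 22 (1969).
\bibitem[Ya]{Ya} K. Yamagata, \emph{A note on a problem of Matlis}, Proc. Japan
Acad. 49 (1973).
\end{thebibliography}

\end{document}
```

**Correction to Corollary 2.12.** In that corollary, the abstract and the Introduction, "extension of a free module by a divisible module" should read "extension of a free module by a *torsion-free* divisible module", that is, a sequence of the form (1). The first two paragraphs of the corollary's proof establish this statement in full. Disregard the third paragraph, since nothing is claimed about divisible quotients with torsion. No other result depends on it.
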